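\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\ggo}{\mathfrak{g}}\newcommand{\hg}{\mathfrak{h}}\newcommand{\pg}{\mathfrak{p}}
\newcommand{\ag}{\mathfrak{a}}\newcommand{\ngo}{\mathfrak{n}}\newcommand{\mg}{\mathfrak{m}}
\newcommand{\ug}{\mathfrak{u}}\newcommand{\qg}{\mathfrak{q}}\newcommand{\kg}{\mathfrak{k}}
\newcommand{\cca}{\mathcal{C}}\newcommand{\mca}{\mathcal{M}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Spe}{\mathrm{Sp}}\newcommand{\U}{\mathrm{U}}\newcommand{\Sl}{\mathrm{SL}}
\newcommand{\jq}{\mathbf{j}}\newcommand{\kq}{\mathbf{k}}
\newcommand{\Ricci}{\operatorname{Ric}}\newcommand{\ricci}{\operatorname{Rc}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Ker}{\operatorname{Ker}}

\theoremstyle{plain}
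\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{On Ricci negative homogeneous spaces and their universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Homogeneous spaces admitting invariant metrics of negative sectional, positive Ricci or positive scalar curvature are described by simple structural criteria.  We prove that negative Ricci curvature behaves in the opposite way: any system of strict polynomial inequalities can be encoded in the existence of an invariant Ricci negative metric.  Already among homogeneous spaces diffeomorphic to $S^2\times\RR^n$, the existence problem is $\exists\RR$-complete, hence NP-hard, and the cone of Ricci negative derivations can have the homotopy type of any finite complex.  We also show that every split semisimple Lie group of rank at least two, including $\Spe(2,\RR)$ and $G_2$, has a Ricci negative left-invariant metric.
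\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Whether a homogeneous space $G/H$ carries an invariant metric with a given sign of the curvature can usually be read off from the pair $(G,H)$.  There is one with positive Ricci curvature exactly when $G/H$ is compact with finite fundamental group \cite{Brs}, and one with positive scalar curvature exactly when its universal cover is not a Euclidean space \cite{BB}.  Heintze \cite{Hnt} showed that the homogeneous manifolds of negative sectional curvature come from extensions of nilpotent Lie algebras by a positive derivation, and Azencott-Wilson \cite{AznWls} treated non-positive curvature.

No such description has been found for $\Ricci<0$.  In the 1980s, Leite-Dotti \cite{LtDtt} and Dotti-Leite-Miatello \cite{DLM} constructed Ricci negative metrics on many non-compact simple Lie groups; $\Sl_2(\CC)$, $\Spe(2,\RR)$ and the split form of $G_2$ are among the cases left open (see \cite{DL,LW}).  Will \cite{Wll1,Wll2} and E.~Lauret-Will \cite{ELW} later discovered examples with a compact Levi factor.  Very recently, Li \cite{Li} proved that if the Levi factor is compact and some element of the radical acts positively on the nilradical, then such a metric exists if and only if the Levi subalgebra acts faithfully on the nilradical.

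In the solvable case, Nikolayevsky-Nikonorov \cite{NklNkn} gave a necessary and a sufficient condition, and complete answers were obtained for abelian, Heisenberg and filiform nilradicals \cite{NklNkn,Nkl}.  In each of them, some element of the Lie algebra is required to act on the nilradical by a derivation whose real part lies in an open convex cone.  Der\'e-Lauret \cite{DL} related this to the convexity properties of the moment map and asked what kind of set the Ricci negative derivations form in general (see also \cite{LW,Gtr}).  All these works are steps towards the following problem:
\begin{quote}
Find a structural criterion which decides whether a homogeneous space admits an invariant metric with $\Ricci<0$.
\end{quote}

Our main result shows that, in this generality, the problem contains the solvability of arbitrary systems of polynomial inequalities.  It is a universality theorem in the spirit of Mn\"ev's \cite{Mnv} for point configurations.

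In Section \ref{RNder}, we introduce a family of homogeneous spaces $G/H$, where $G$ is a semi-direct product of a compact group times a vector group with a $2$-step nilpotent group.  They are fibered by solvmanifolds over a product of $2$-spheres, and we determine their cone $\cca$ of Ricci negative derivations exactly (see Theorem \ref{cone}).  The cone of the fiber is a convex polyhedral one, in agreement with the picture above.  However, each sphere adds one non-linear inequality.  Its positive curvature can only be overcome by distorting the metric on the nilpotent group, and the negative eigenvalues of the derivation limit the distortion available.

In Section \ref{univ-sec}, we prove that these inequalities can simulate any others.  Given a cone $S$ defined by strict polynomial inequalities, we construct a space $G/H$ whose cone $\cca$ projects onto $S$ by a homotopy equivalence (see Theorem \ref{main}).  In particular, $G/H$ has an invariant metric with $\Ricci<0$ if and only if $S\neq\emptyset$.  The following already happens among homogeneous spaces diffeomorphic to $S^2\times\RR^n$:
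\begin{itemize}
\item Deciding whether there is an invariant Ricci negative metric is $\exists\RR$-complete, that is, as hard as deciding whether a system of real polynomial equations has a solution (see Corollary \ref{hard}).

\item The cone of Ricci negative derivations can have the homotopy type of any finite simplicial complex, and so can the space of invariant Ricci negative metrics, up to taking finitely many copies (see Corollary \ref{homot}).

\item There are spaces which admit invariant Ricci negative metrics, but only with a Ricci pinching ratio doubly exponential in the dimension (see Corollary \ref{pinch}).
\end{itemize}

Thus, unless $\mathrm{P}=\mathrm{NP}$, no criterion that can be checked in polynomial time solves the problem above.  Unless $\mathrm{NP}=\mathrm{coNP}$, no list of obstructions that can be verified in polynomial time is complete.  The second item should be compared with Lohkamp's theorem \cite{Lhk} that the space of all Ricci negative metrics on a closed manifold of dimension at least three is contractible.

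Non-trivial isotropy is essential in our construction, so it does not rule out structural answers for left-invariant metrics on Lie groups.  In Section \ref{split-sec} we give one: a split semisimple Lie group admits a Ricci negative metric if and only if its rank is at least two.  This settles the cases of $\Spe(2,\RR)$ and $G_2$.  We do not decide the case of $\Sl_2(\CC)$.

\section{Preliminaries}\label{preli}

\subsection{Ricci curvature}
Let $G/H$ be a homogeneous space with $G$ connected and $H$ compact, and let $\ggo=\hg\oplus\pg$ be a reductive decomposition.  Invariant metrics $g$ are identified with $\Ad(H)$-invariant inner products $\la\cdot,\cdot\ra$ on $\pg$.  The {\it mean curvature vector} $Y_g\in\pg$ is defined by $\la Y_g,X\ra=\tr\ad X$ for all $X\in\pg$.  If $\{X_i\}$ is an orthonormal basis of $\pg$ and $B$ is the Killing form of $\ggo$, then the Ricci tensor is given by (see \cite[7.38]{Bss})
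\begin{equation}\label{ric}
\begin{aligned}
\ricci(X,X)=&-\tfrac12\sum_i|[X,X_i]_\pg|^2+\tfrac14\sum_{i,j}\la[X_i,X_j]_\pg,X\ra^2\\
&-\tfrac12B(X,X)-\la[Y_g,X]_\pg,X\ra .
\end{aligned}
\end{equation}
We denote by $\Ricci$ the Ricci operator and by $\mca_-(G/H)$ the space of all $G$-invariant metrics with $\Ricci<0$.

\subsection{Open sets with convex fibers}
The following standard fact will be used repeatedly.

\begin{lemma}\label{fibers}
Let $O\subset\RR^a\times\RR^b$ be an open set and let $\pi:O\to\RR^a$ be the projection.  If all the fibers of $\pi$ are convex, then $\pi:O\to\pi(O)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Since $O$ is open, $\pi$ has constant local sections.  A partition of unity glues them into a global section over $\pi(O)$, onto whose image $O$ retracts linearly along the fibers.
\end{proof}

\subsection{The class $\exists\RR$}\label{ER-sec}
A decision problem belongs to $\exists\RR$ if it can be reduced in polynomial time to deciding whether a finite system of polynomial equations and inequalities with integer coefficients has a real solution.  This class contains NP (see e.g.\ \cite{SchStf}).  We need two known results.

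\begin{theorem}\label{inv}\cite{AAM}
It is $\exists\RR$-complete to decide whether a system of equations, each of the form $x_a=1$, $x_a+x_b=x_c$ or $x_ax_b=1$, has a solution in $[\tfrac12,2]^d$.
\end{theorem}

The next one is a special case of \cite[Theorem 1.1]{JPT}.

\begin{theorem}\label{gap}\cite{JPT}
There is an absolute constant $c$ with the following property.  If $F$ is a polynomial of degree at most $4$ in $d\geq2$ variables, with integer coefficients of absolute value at most $h\geq 1$, and its minimum on $[\tfrac12,2]^d$ is positive, then this minimum is at least $2^{-2^q}$ for any $q\geq c(d+\log h)$.
\end{theorem}

\section{Ricci negative derivations}\label{RNder}

\subsection{A family of homogeneous spaces}\label{family}
We fix a real vector space $\ag\neq0$, positive integers $l,K,L$ and linear forms
$$
\lambda_i,\;\alpha_{jk},\;\beta_{jk}\in\ag^*,\qquad 1\leq i\leq L,\quad 1\leq j\leq l,\quad 1\leq k\leq K.
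$$
It is assumed that the $\lambda_i$ span $\ag^*$ and that
\begin{equation}\label{hyp}
\alpha_{jk}>\beta_{jk}>0\quad\mbox{on}\quad\Lambda:=\{Y\in\ag:\lambda_i(Y)>0\mbox{ for all }i\}.
\end{equation}

Let $\HH=\CC\oplus\CC\jq$ denote the quaternions, and consider the $2$-step nilpotent real Lie algebra $\qg=V\oplus W\oplus Z$, where $V=W=Z=\HH$ and
$$
[(v,w,z),(v',w',z')]=(0,0,vw'-v'w).
$$
The group $\Spe(1)^3$ acts on $\qg$ by automorphisms:
\begin{equation}\label{act}
(a,b,c)\cdot(v,w,z)=(av\bar b,\,bw\bar c,\,az\bar c).
\end{equation}
We write $V=V^+\oplus V^-$, where $V^+=\CC$ and $V^-=\CC\jq$.  Take a copy $\qg_{jk}$ of $\qg$ for each pair $(j,k)$ and a copy $\CC_i$ of the abelian Lie algebra $\CC$ for each $i$, and set
$$
\ngo:=\bigoplus_{j,k}\qg_{jk}\oplus\bigoplus_i\CC_i,\qquad
U:=\Spe(1)^l\times(\U(1)\times\Spe(1))^{lK}\times\U(1)^L .
$$
An element $((a_j),(b_{jk},c_{jk}),(\zeta_i))\in U$ acts on $\qg_{jk}$ as $(a_j,b_{jk},c_{jk})$ and on $\CC_i$ by multiplication by $\zeta_i$.  Note that the same factor $a_j$ acts on $K$ different copies of $\qg$.

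Each $Y\in\ag$ defines a diagonal derivation $D_Y$ of $\ngo$, commuting with $U$, whose eigenvalues are the following forms evaluated at $Y$:
$$
\begin{array}{c|c|c|c}
V_{jk}&W_{jk}&Z_{jk}&\CC_i\\ \hline
-2\beta_{jk}&\alpha_{jk}+3\beta_{jk}&\alpha_{jk}+\beta_{jk}&\lambda_i
\end{array}
$$
The map $Y\mapsto D_Y$ is injective, and $\tr D_Y=8\sum(\alpha_{jk}+\beta_{jk})(Y)+2\sum\lambda_i(Y)$ is positive on $\Lambda$.

Let $A$ and $N$ be the simply connected Lie groups with Lie algebras $\ag$ (abelian) and $\ngo$.  We define
$$
G:=(U\times A)\ltimes N,\qquad H:=\U(1)^l\times(\U(1)\times\Spe(1))^{lK}\times\U(1)^L\subset U.
$$
Thus $G/H$ is diffeomorphic to $(S^2)^l\times\RR^n$, where $n=\dim\ag+12lK+2L$.  A reductive complement is given by $\pg=\mg\oplus\ag\oplus\ngo$, where $\mg=\mg_1\oplus\dots\oplus\mg_l$ and $\mg_j$ is the span of $\jq,\kq$ in the Lie algebra of the factor $a_j$.

For $0\neq Y\in\ag$, we also consider the rank-one extension $G_Y:=(U\times\exp\RR Y)\ltimes N$.  The following is the analogue for $G/H$ of the notion studied in \cite{DL}.

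\begin{definition}
The derivation $D_Y$ is called {\it Ricci negative} if $\tr D_Y>0$ and $G_Y/H$ admits a $G_Y$-invariant metric with $\Ricci<0$.  The cone of all such $Y\in\ag$ is denoted by $\cca$.
\end{definition}

\subsection{Invariant metrics and their Ricci operators}

\begin{lemma}\label{irred}
The group $H$ acts trivially on $\ag$, and the $H$-modules $\mg_j$, $V^+_{jk}$, $V^-_{jk}$, $W_{jk}$, $Z_{jk}$, $\CC_i$ are non-trivial, irreducible and pairwise inequivalent.
\end{lemma}

\begin{proof}
The factor $c_{jk}$ acts irreducibly on $W_{jk}$ and $Z_{jk}$, and the other modules are planes on which $H$ acts by non-trivial rotations.  The factors of $H$ acting non-trivially are
$$
\begin{array}{c|c|c|c|c}
\mg_j&V^\pm_{jk}&W_{jk}&Z_{jk}&\CC_i\\ \hline
a_j&a_j,\,b_{jk}&b_{jk},\,c_{jk}&a_j,\,c_{jk}&\zeta_i
\end{array}
$$
It only remains to distinguish $V^+_{jk}$ from $V^-_{jk}$.  On them $H$ acts by left multiplication by $a_j\bar b_{jk}$ and $a_jb_{jk}$, respectively, and these characters have different kernels.
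\end{proof}

An invariant metric is therefore given by an arbitrary inner product on $\ag$ and by positive multiples
$$
s_j,\quad v^+_{jk},\quad v^-_{jk},\quad w_{jk},\quad z_{jk},\quad e_i
$$
of the standard inner products on the modules in the lemma, all summands being orthogonal.  Since $\tr\ad X=0$ for $X\in\mg\oplus\ngo$, one has that $Y_g\in\ag$.

Assume that the linear form $\tr D:X\mapsto\tr D_X$ on $\ag$ is nonzero.  An inner product on $\ag$ then amounts to an inner product on $\Ker(\tr D)$ together with the vector $Y_g$, which can be {\it any} vector with $\tr D_{Y_g}>0$.  Indeed, the inner product is recovered from $Y_g\perp\Ker(\tr D)$ and $|Y_g|^2=\tr D_{Y_g}$.  We replace the parameters $v^\pm_{jk}$ by
$$
r_{jk}:=\frac{v^+_{jk}}{v^-_{jk}},\qquad f_{jk}:=\frac{z_{jk}}{v^+_{jk}w_{jk}},
$$
and introduce the function
$$
\phi(r):=r+\frac1r-2 .
$$
It satisfies $\phi(r)=\phi(1/r)$ and increases from $0$ to $\infty$ on $[1,\infty)$.

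\begin{lemma}\label{ricci}
The Ricci operator of an invariant metric $g$ on $G/H$ preserves $\ag$ and is negative definite there.  On the other summands, it is the following multiple of the identity:
$$
\begin{array}{c|l}
\mg_j&\big(4-\sum_k\phi(r_{jk})\big)/s_j\\[2pt]
V^+_{jk}&2\beta-2f+(r-1/r)/s_j\\[2pt]
V^-_{jk}&2\beta-2rf-(r-1/r)/s_j\\[2pt]
W_{jk}&-(1+r)f-\alpha-3\beta\\[2pt]
Z_{jk}&(1+r)f-\alpha-\beta\\[2pt]
\CC_i&-\lambda_i(Y_g)
\end{array}
$$
Here $r=r_{jk}$, $f=f_{jk}$, $\alpha=\alpha_{jk}(Y_g)$ and $\beta=\beta_{jk}(Y_g)$.
\end{lemma}

\begin{proof}
By Lemma \ref{irred}, $\Ricci$ preserves each summand and is scalar on those other than $\ag$.  Let $\theta(X):=\ad X|_\ngo$, and let $B_\ug$ be the Killing form of the Lie algebra of $U$, extended by zero on $\ag$.  Since $[\mg,\mg]\subset\hg$, we have that $[\pg,\pg]_\pg\subset\ngo$.  Moreover, $B$ vanishes on $\ngo$.  Formula \eqref{ric} therefore gives
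\begin{align}
\ricci(X,X)&=-\tfrac12B_\ug(X,X)-\tfrac12\tr\big(\theta(X)^t\theta(X)+\theta(X)^2\big),\qquad X\in\mg\oplus\ag,\label{hor}\\
\Ricci|_\ngo&=\Ricci_\ngo+\tfrac12\sum_i[\theta(X_i),\theta(X_i)^t]-D_{Y_g},\label{ver}
\end{align}
where $\{X_i\}$ is an orthonormal basis of $\mg\oplus\ag$ and $\Ricci_\ngo$ is the Ricci operator of $N$.

For $X\in\ag$, the operator $\theta(X)=D_X$ is symmetric.  Hence $\ricci(X,X)=-\tr D_X^2<0$ if $X\neq0$, and $\ag$ does not contribute to the sum in \eqref{ver}.

Let now $X$ be $\jq$ or $\kq$ in $\mg_j$, so that $|X|^2=s_j$ and $B_\ug(X,X)=-8$.  The operator $\theta(X)$ is left multiplication by $X$ on $V_{jk}$ and $Z_{jk}$, for each $k$, and vanishes on all other summands.  It is skew-symmetric on $Z_{jk}$.  On $V_{jk}$, it interchanges $V^+_{jk}$ and $V^-_{jk}$ and has square $-I$, and
$$
\theta(X)^t\theta(X)=r^{\mp1}I,\qquad \theta(X)\theta(X)^t=r^{\pm1}I\qquad\mbox{on } V^\pm_{jk}.
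$$
So $V_{jk}$ contributes $-\tfrac12(2r+2/r-4)=-\phi(r)$ to \eqref{hor}, which gives the first line of the table.  The sum in \eqref{ver} equals $\pm(r-1/r)/s_j$ on $V^\pm_{jk}$ and vanishes on the rest.

Finally, we compute $\Ricci_\ngo$ on $\qg_{jk}$ by using the standard basis of $\HH$ in $V,W,Z$.  The bracket of a basis vector of $V$ with one of $W$ is, up to sign, a basis vector of $Z$.  After normalizing, the square of this structural constant is $f$ for $V^+$ and $rf$ for $V^-$.  Each basis vector of $V^\pm$ occurs in four such brackets.  Each one of $W$ or $Z$ occurs in two brackets of each type.  By \eqref{ric}, the eigenvalues of $\Ricci_\ngo$ on $V^+$, $V^-$, $W$, $Z$ are respectively
$$
-2f,\qquad -2rf,\qquad -(1+r)f,\qquad (1+r)f .
$$
As $\Ricci_\ngo$ vanishes on $\CC_i$, the table follows from \eqref{ver}.
\end{proof}

\begin{corollary}\label{cond}
An invariant metric $g$ on $G/H$ has $\Ricci<0$ if and only if $Y_g\in\Lambda$ and, for all $j,k$,
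\begin{align}
&\textstyle\sum_k\phi(r_{jk})>4,\label{c1}\\
&\min\{1,r\}\,f>\beta+|r-1/r|/(2s_j),\label{c2}\\
&(1+r)f<\alpha+\beta .\label{c3}
\end{align}
\end{corollary}

\begin{proof}
Negativity on all $\CC_i$ means that $Y_g\in\Lambda$, and by \eqref{hyp} it implies negativity on $W_{jk}$.  Conditions \eqref{c1} and \eqref{c3} express negativity on $\mg_j$ and $Z_{jk}$.  Condition \eqref{c2} says that the larger of the two eigenvalues on $V^\pm_{jk}$ is negative; this is the one on $V^+_{jk}$ if $r\geq1$ and the one on $V^-_{jk}$ if $r\leq1$.
\end{proof}

\subsection{The cone of Ricci negative derivations}

\begin{theorem}\label{cone}
For $Y\in\ag$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $D_Y$ is Ricci negative.
\item[(ii)] $Y=Y_g$ for some $g\in\mca_-(G/H)$.
\item[(iii)] $Y\in\Lambda$ and $\displaystyle\sum_{k=1}^K\phi\Big(\frac{\alpha_{jk}(Y)}{\beta_{jk}(Y)}\Big)>4$ for $j=1,\dots,l$.
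\end{itemize}
In particular, $G/H$ admits an invariant Ricci negative metric if and only if $\cca\neq\emptyset$.
\end{theorem}

\begin{proof}
Assume part (ii).  By \eqref{c2} and \eqref{c3},
$$
1+\max\{r,1/r\}=\frac{(1+r)f}{\min\{1,r\}f}<\frac{\alpha+\beta}{\beta}.
$$
Hence $\phi(r)<\phi(\alpha/\beta)$ for each $(j,k)$, and part (iii) follows from \eqref{c1}.

Conversely, assume part (iii).  Then $\tr D_Y>0$, so we can choose the inner product on $\ag$ with $Y_g=Y$.  Take $r_{jk}\in(1,\alpha/\beta)$ so close to $\alpha/\beta$ that \eqref{c1} holds.  The interval $\big(\beta,(\alpha+\beta)/(1+r)\big)$ is non-empty, and we pick $f_{jk}$ in it.  Then \eqref{c3} holds, and so does \eqref{c2} for $s_j$ large enough.

It remains to consider part (i).  Both (i) and (iii) imply that $\tr D_Y>0$.  In that case, $G_Y/H$ is the member of our family obtained by restricting all the forms to $\RR Y$, and the mean curvature vectors of its invariant metrics are the positive multiples of $Y$.  Since (iii) is invariant under positive scaling, the equivalence of (ii) and (iii) for $G_Y/H$ shows that (i) is equivalent to (iii).
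\end{proof}

\begin{remark}
That a compact group acting by operators which are not skew-symmetric produces negative Ricci curvature, through the last term in \eqref{hor}, is the mechanism behind the examples in \cite{Wll1,Wll2,ELW,Li}.  That brackets can compensate for negative eigenvalues of a derivation comes from \cite{NklNkn,DL}.  The new feature here is that the isotropy makes these two effects compete, at an exactly computable rate.

Without the spheres there is no competition.  Taking $r=1$ and $\beta<f<(\alpha+\beta)/2$, one sees that every $Y\in\Lambda$ is Ricci negative for $\ngo$ in the sense of \cite{DL}.  Conversely, such derivations are positive on the center (see \cite[Theorem 2]{NklNkn}).  So the cone of the solvable fiber is the convex cone $\Lambda$.
\end{remark}

\begin{example}
Let $l=1$, $K=2$, $\ag=\RR^3$ with coordinates $(\alpha_{11},\alpha_{12},\beta)$, and $\beta_{11}=\beta_{12}=\beta$.  Take as $\lambda_i$ the forms $\beta$, $\alpha_{11}-\beta$ and $\alpha_{12}-\beta$.  Since $\phi(6)>4$, the points $(30,6,5)$ and $(6,30,5)$ belong to $\cca$.  Their midpoint does not, because $2\phi(18/5)=169/45<4$.  Thus $\cca$ is not convex.
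\end{example}

Under a mild extra assumption, the cone $\cca$ also determines the topology of the space of Ricci negative metrics.

\begin{proposition}\label{space}
Assume that, for each $j$ and each $Y\in\Lambda$, any $K-1$ of the summands in Theorem \ref{cone}, (iii) add up to at most $4$.  Then $\mca_-(G/H)$ is the disjoint union of $2^{lK}$ open subsets, which are permuted transitively by automorphisms of $G$ preserving $H$.  The map $g\mapsto Y_g$ is a homotopy equivalence from each of them onto $\cca$.
\end{proposition}

\begin{proof}
We may assume that $\cca\neq\emptyset$.  We have seen that $\phi(r_{jk})<\phi(\alpha/\beta)$ for any $g\in\mca_-(G/H)$, so the hypothesis and \eqref{c1} imply that $r_{jk}\neq1$ for all $(j,k)$.  The signs of the numbers $r_{jk}-1$ therefore split $\mca_-(G/H)$ into $2^{lK}$ open subsets.

Let $(1,\jq,1)$ act on a single $\qg_{jk}$ as in \eqref{act}, and trivially on the other ideals.  This automorphism of $\ngo$ commutes with $\ag$ and with all the factors of $U$ except $b_{jk}$, which it conjugates to $\bar b_{jk}$.  It therefore extends to an automorphism of $G$ preserving $H$.  The extension interchanges $V^+_{jk}$ and $V^-_{jk}$, so it replaces $r_{jk}$ by $1/r_{jk}$ and leaves $Y_g$ unchanged.

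Hence it is enough to consider the subset where $r_{jk}>1$ for all $(j,k)$.  There we use $y_{jk}:=\phi(r_{jk})>0$ as a coordinate instead of $r_{jk}$.  The inner product on $\Ker(\tr D)$ and the parameters $w_{jk},z_{jk},e_i$ do not enter in Corollary \ref{cond}, so they contribute a contractible factor.  What remains is an open set with coordinates $(Y_g,y,f,s)$, from which we successively forget $s$, $f$ and $y$:
\begin{itemize}
\item For fixed $(Y_g,y,f)$, the admissible values of each $s_j$ form a half-line or the empty set.
\item For fixed $(Y_g,y)$ such that \eqref{c1} holds, those of each $f_{jk}$ are given by $\beta<f<(\alpha+\beta)/(1+r)$.
\item For fixed $Y_g\in\Lambda$, those of $y$ are given by $0<y_{jk}<\phi(\alpha/\beta)$ and $\sum_ky_{jk}>4$.
\end{itemize}
All these fibers are convex, so the result follows from Lemma \ref{fibers} and Theorem \ref{cone}.
\end{proof}

\section{Universality}\label{univ-sec}

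We now show that the inequalities in Theorem \ref{cone} can simulate arbitrary ones.  This is done in two steps, each of which costs one auxiliary variable.

\subsection{Polynomials and sums of reciprocals}

\begin{lemma}\label{recip}
Let $p$ be a nonzero homogeneous polynomial of degree $e\geq1$ on $\RR^d$, with integer coefficients and $T$ monomials.  Then there are at most $2^e(e+1)T$ integers $c_k$ and integral linear forms $b_k(x,t)$ on $\RR^d\times\RR$, one of which is $t$, with the following property.  For $x\in\RR^d_{>0}$, the set
$$
\Big\{t\in\RR:\; b_k(x,t)>0\mbox{ for all }k,\quad\sum_k\frac{c_k}{b_k(x,t)}>0\Big\}
$$
is a half-line $(t_0,\infty)$ if $p(x)>0$, and is empty otherwise.
\end{lemma}

\begin{proof}
By applying the polarization identity
$$
e!\,x_{i_1}\cdots x_{i_e}=\sum_{\emptyset\neq I\subset\{1,\dots,e\}}(-1)^{e-|I|}\Big(\sum_{a\in I}x_{i_a}\Big)^e
$$
to each monomial, we write $e!\,p=\sum_\nu a_\nu\ell_\nu^e$.  There are at most $2^eT$ terms, the $a_\nu$ are nonzero integers, and the integral linear forms $\ell_\nu$ are positive on $\RR^d_{>0}$.  Let $\sigma_\nu$ be the sign of $a_\nu$.  We let $k$ run over the pairs $(\nu,i)$, $0\leq i\leq e$, and define
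$$
b_k:=t+i\sigma_\nu\ell_\nu(x),\qquad c_k:=(-1)^i\binom ei\sigma_\nu^e\,a_\nu .
$$
For fixed $x$, all the $b_k$ are positive precisely when $t$ lies in a half-line $J\subset(0,\infty)$.  The partial fraction expansion
$$
\sum_{i=0}^e(-1)^i\binom ei\frac1{t+ih}=\frac{e!\,h^e}{t(t+h)\cdots(t+eh)},
$$
with $h=\sigma_\nu\ell_\nu$, gives that
$$
\frac{t^{e+1}}{e!}\sum_k\frac{c_k}{b_k}=\sum_\nu\frac{a_\nu\ell_\nu^e}{\prod_{i=1}^e(1+i\sigma_\nu\ell_\nu/t)} .
$$
On $J$, the denominators on the right are positive.  They decrease with $t$ if $a_\nu>0$ and increase if $a_\nu<0$.  Thus every summand is strictly increasing in $t$, and the sum tends to $e!\,p(x)$ as $t\to\infty$, concluding the proof.
\end{proof}

\subsection{A concave reparametrization}
Although $\phi$ is convex, it becomes concave after a suitable M\"obius transformation.  Given a positive integer $m$, we set
\begin{equation}\label{defchi}
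K:=4m(m+1),\qquad M(\xi):=1+\frac1m+\frac{\xi}{8m(1+\xi)},\qquad\chi:=\phi\circ M .
\end{equation}

\begin{lemma}\label{concave}
On the interval $|\xi|<\tfrac12$, one has that $M>1$ and $\chi$ is concave.  Moreover, $\chi(0)=4/K$ and $0<\chi'(0)<1/K$.
\end{lemma}

\begin{proof}
On this interval $\xi/(1+\xi)>-1$, so $M>1+\frac7{8m}$ and
$$
\phi'(M)=1-M^{-2}>1-M^{-1}>\frac7{8m+7}\geq\frac7{15m}.
$$
Since $M''=-16m(1+\xi)(M')^2$ and $\phi''(M)=2M^{-3}<2$, we obtain that
$$
\chi''=(M')^2\big(\phi''(M)-16m(1+\xi)\phi'(M)\big)<(M')^2\big(2-\tfrac{56}{15}\big)<0 .
$$
Finally, $\chi(0)=\frac1{m(m+1)}$ and $\chi'(0)=\frac{2m+1}{8m(m+1)^2}<\frac1{4m(m+1)}$.
\end{proof}

\subsection{The universality theorem}
Let $\Omega\subset\RR^d_{>0}$ be an open polyhedral cone, defined by the positivity of $h$ integral linear forms, among which are the coordinates.  Let $p_1,\dots,p_l$, $l\geq1$, be homogeneous polynomials of positive degree with integer coefficients, and consider
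$$
S:=\{x\in\Omega:p_1(x)>0,\dots,p_l(x)>0\}.
$$

\begin{theorem}\label{main}
There is a homogeneous space $G/H$ as in Section \ref{family}, diffeomorphic to $(S^2)^l\times\RR^n$ and with $\ag=\RR^d\times\RR^2$, which has the following properties:
\begin{itemize}
\item[(i)] $G/H$ admits an invariant metric with $\Ricci<0$ if and only if $S\neq\emptyset$.

\item[(ii)] The projection $\ag\to\RR^d$ maps the cone $\cca$ of Ricci negative derivations onto $S$, and $\cca\to S$ is a homotopy equivalence.

\item[(iii)] $\mca_-(G/H)$ is a finite disjoint union of open subsets, permuted transitively by automorphisms of $G$, each of which is homotopy equivalent to $S$.

\item[(iv)] The structural constants of $\ggo$ are integers.  If the degrees of the $p_j$ are bounded, then they can be computed in polynomial time and $\dim G=O(h+lT)$, where $T$ is the largest number of monomials of a $p_j$.
\end{itemize}
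\end{theorem}

\begin{proof}
Apply Lemma \ref{recip} to each $p_j$ to obtain integers $c_{jk}$ and forms $b_{jk}(x,t)$.  Choose the least $m\geq1$ such that $K=4m(m+1)$ is at least the number of terms for every $j$.  By adding terms with $c_{jk}=0$ and $b_{jk}=t$, we can assume that $k$ runs from $1$ to $K$.

We denote by $(x,t,u)$ the coordinates of $\ag=\RR^d\times\RR^2$ and define
$$
\beta_{jk}:=8m(b_{jk}+c_{jk}u),\qquad\alpha_{jk}:=8(m+1)(b_{jk}+c_{jk}u)+c_{jk}u .
$$
As $\lambda_i$, we take the $h$ forms defining $\Omega$, the form $u$, and all the forms $b_{jk}\pm Kc_{jk}u$.  They span $\ag^*$, since $t$ is one of the $b_{jk}$.  Setting $\xi_{jk}:=c_{jk}u/b_{jk}$, we have that
$$
\Lambda=\big\{(x,t,u):\;x\in\Omega,\quad u>0,\quad b_{jk}>0,\quad|\xi_{jk}|<1/K\mbox{ for all }j,k\big\}.
$$
On $\Lambda$, it holds that $\beta_{jk}>0$ and $\alpha_{jk}/\beta_{jk}=M(\xi_{jk})>1$.  Thus \eqref{hyp} is satisfied and we obtain a space $G/H$, for which part (iv) is clear from the construction.

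According to Theorem \ref{cone}, $\cca$ is the open subset of $\Lambda$ where
$$
\Psi_j:=\sum_{k=1}^K\chi\Big(\frac{c_{jk}u}{b_{jk}(x,t)}\Big)>4,\qquad j=1,\dots,l .
$$
Fix $(x,t)$ such that $x\in\Omega$ and $b_{jk}>0$ for all $j,k$.  The values of $u$ such that $(x,t,u)\in\Lambda$ form an interval starting at $0$.  By Lemma \ref{concave}, $\Psi_j$ is a concave function of $u$ on this interval, and
$$
\Psi_j|_{u=0}=4,\qquad\frac{\partial\Psi_j}{\partial u}\Big|_{u=0}=\chi'(0)\sum_k\frac{c_{jk}}{b_{jk}},\qquad\chi'(0)>0 .
$$
Hence the set where $\Psi_j>4$ is a non-empty interval starting at $0$ if $\sum_kc_{jk}/b_{jk}>0$, and is empty otherwise.  It follows that forgetting $u$ maps $\cca$, with convex fibers, onto the open set
$$
\cca':=\Big\{(x,t):\;x\in\Omega,\quad b_{jk}>0,\quad\sum_k\frac{c_{jk}}{b_{jk}}>0\mbox{ for all }j,k\Big\}.
$$
By Lemma \ref{recip}, forgetting $t$ maps $\cca'$ onto $S$, and the fibers are half-lines.  Part (ii) now follows from Lemma \ref{fibers}, and part (i) from Theorem \ref{cone}.

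Finally, on $\Lambda$ the concavity of $\chi$ gives that
$$
\chi(\xi_{jk})\leq\chi(0)+\chi'(0)\xi_{jk}<\frac4K+\frac1{K^2}.
$$
Any $K-1$ of these numbers therefore add up to less than $4-\frac4K+\frac1K<4$.  So Proposition \ref{space} applies, and part (iii) follows.
\end{proof}

\subsection{Applications}
A single sphere is enough for all the applications below.  We use the following observation.  Let $\square\subset\RR^d_{>0}$ be an open box with rational vertices and let $P$ be a nonzero polynomial with integer coefficients.  By adding a variable $x_0$, we can take as $\Omega$ the cone over $\{1\}\times\square$ and as $p_1$ a homogenization of $P$.  Then $l=1$ and
\begin{equation}\label{affine}
S\simeq\RR_{>0}\times\{x\in\square:P(x)>0\}\qquad\mbox{(diffeomorphic).}
\end{equation}

\begin{corollary}\label{homot}
For any finite simplicial complex $\Sigma$, there is a homogeneous space $G/H$ diffeomorphic to $S^2\times\RR^n$ such that $\cca$ is homotopy equivalent to $\Sigma$, and $\mca_-(G/H)$ is homotopy equivalent to a disjoint union of finitely many copies of $\Sigma$.
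\end{corollary}

\begin{proof}
Embed $\Sigma$ in an open box $\square$ of large dimension.  It has a smooth compact regular neighborhood $\{F\geq0\}\subset\square$, where $F$ is smooth on $\overline{\square}$, negative on $\partial\square$, and has $0$ as a regular value.  If $P$ is a polynomial with rational coefficients which is sufficiently $C^1$-close to $F$ on $\overline\square$, then $\{x\in\square:P(x)>0\}$ is diffeomorphic to $\{F>0\}$, and so it is homotopy equivalent to $\Sigma$.  Clear denominators and apply Theorem \ref{main} and \eqref{affine}.
\end{proof}

In the next statement, a simply connected homogeneous space $G/H$ with $H$ compact is given by rational structural constants of $\ggo$, relative to a basis adapted to a reductive decomposition $\ggo=\hg\oplus\pg$.

\begin{corollary}\label{hard}
Deciding whether $G/H$ admits an invariant metric with $\Ricci<0$ is $\exists\RR$-complete, and in particular NP-hard.  This remains true for the spaces in Section \ref{family} which are diffeomorphic to $S^2\times\RR^n$.
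\end{corollary}

\begin{proof}
Take as unknowns the matrix of an orthonormal basis of $\pg$, its inverse, and an invertible matrix $E$, also with its inverse.  By \eqref{ric}, invariance under $\ad\hg$ and the identity $\Ricci=-E^tE$ form a system of polynomial equations of polynomial size.  So the problem is in $\exists\RR$.

To prove hardness, we replace equations by one strict inequality through repeated squaring, a standard device (see e.g.\ \cite{SchStf}).  Consider a system as in Theorem \ref{inv}, with $d\geq2$.  Let $F(x)$ be the sum of the squares of the differences between the two sides of its equations, and choose $q\geq1$ as in Theorem \ref{gap}, of polynomial size.  On the box $(\tfrac12,2)^d\times(0,\tfrac14)^{q+1}$, we define the quartic polynomial
\begin{equation}\label{defP}
P(x,y_0,\dots,y_q):=y_q^2-F(x)-4\sum_{i=0}^{q-1}(y_{i+1}-y_i^2)^2 .
\end{equation}
If the system has a solution in $[\tfrac12,2]^d$, then $P>0$ at some point of the box: take $y_{i+1}=y_i^2$ for all $i$ and $x$ close enough to the solution.

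Conversely, assume that $P>0$ at some point.  Then $y_{i+1}<y_i^2+\tfrac12y_q$ for all $i$.  Whenever $y_q\leq y_{i+1}$, this gives that $y_{i+1}<2y_i^2<y_i$.  By descending induction from $i=q-1$, we obtain that $2y_{i+1}<(2y_i)^2$ for all $i$.  Since $2y_0<\tfrac12$,
\begin{equation}\label{tiny}
y_q<2^{-2^q}.
\end{equation}
Thus $F(x)<y_q^2<2^{-2^q}$.  By Theorem \ref{gap}, the minimum of $F$ on $[\tfrac12,2]^d$ is zero, that is, the system has a solution.

It follows from Theorem \ref{main}, (i), (iv) and \eqref{affine} that we can construct in polynomial time a space $G/H$, diffeomorphic to $S^2\times\RR^n$, which admits an invariant Ricci negative metric if and only if the system is solvable.
\end{proof}

\begin{corollary}\label{pinch}
There is a constant $C$ such that, for each $q\geq1$, there is a homogeneous space $G/H$ diffeomorphic to $S^2\times\RR^n$ with the following properties:
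\begin{itemize}
\item[(i)] $\dim G\leq Cq$, and the structural constants of $\ggo$ are integers of absolute value at most $Cq$.
\item[(ii)] $G/H$ admits invariant metrics with $\Ricci<0$.
\item[(iii)] Any such metric has two Ricci eigenvalues whose ratio exceeds $2^{2^q}$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the polynomial \eqref{defP} with $F=0$ and no variables $x_1,\dots,x_d$, homogenized as in \eqref{affine}.  It has $O(q)$ monomials with bounded coefficients, so $K=O(q)$ and part (i) holds.  Part (ii) holds because $S\neq\emptyset$.

The coordinates $x_0$ and $y_q$ are among the forms $\lambda_i$.  By Lemma \ref{ricci}, any $g\in\mca_-(G/H)$ therefore has $-x_0(Y_g)$ and $-y_q(Y_g)$ as Ricci eigenvalues.  Since $Y_g$ projects to a point of $S$, \eqref{tiny} gives that $y_q(Y_g)/x_0(Y_g)<2^{-2^q}$.
\end{proof}

\section{Split semisimple Lie groups}\label{split-sec}

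The role of the isotropy in Section \ref{RNder} was to leave no freedom in the metric on $W$ and $Z$.  On a Lie group there is much more room, and we finish with a class for which the answer is simple.  The groups $\Sl_n(\RR)$, $n\geq3$, and many other split simple groups were treated in \cite{LtDtt,DLM}.  Li \cite{Li} showed that factors $\Sl_2(\RR)$ can be added to any Ricci negative Lie group.  The argument below is uniform, and it also covers $\Spe(2,\RR)$, $G_2$ and $\Sl_2(\RR)\times\Sl_2(\RR)$.

\begin{theorem}\label{split}
A split real semisimple Lie group admits a left-invariant metric with $\Ricci<0$ if and only if its rank is at least two.
\end{theorem}

\begin{proof}
The non-existence for $\mathfrak{sl}_2(\RR)$ is due to Milnor \cite{Mln}.  Assume that the rank is at least two.  Let $\ggo=\kg\oplus\pg$ be a Cartan decomposition, let $\ag\subset\pg$ be a Cartan subalgebra, and consider the inner product $Q:=-B|_\kg\oplus B|_\pg$.  For each positive root $\gamma$, there are $Q$-unit vectors $E_\gamma\in\kg$ and $F_\gamma\in\pg$ such that
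$$
[X,E_\gamma]=\gamma(X)F_\gamma,\qquad[X,F_\gamma]=\gamma(X)E_\gamma,\qquad\forall X\in\ag .
$$
Fix a regular $Q$-unit vector $X_0\in\ag$ and set $c_\gamma:=\gamma(X_0)^2>0$.  Since $2\sum_{\gamma>0}c_\gamma=B(X_0,X_0)=1$ and there are at least two positive roots, $c_\gamma<\tfrac12$ for all $\gamma$.

Complete $X_0$ to a $Q$-orthonormal basis of $\ag$ and add the vectors $E_\gamma,F_\gamma$ to obtain a basis $\{X_i\}$ of $\ggo$.  For $t>0$, let $g_t$ be the inner product for which this basis is orthogonal and the numbers $x_i:=g_t(X_i,X_i)$ are
$$
t\;\mbox{ for }X_0,\qquad y_\gamma:=1+\frac t{2c_\gamma}\;\mbox{ for }F_\gamma,\qquad 1\;\mbox{ otherwise}.
$$
Since $\ggo$ is unimodular, \eqref{ric} becomes
$$
\ricci_t(X,X)=-\tfrac12B(X,X)+\sum_{i,j}\frac{g_t([X_i,X_j],X)^2-2g_t([X,X_i],X_j)^2}{4x_ix_j}.
$$
We compute the limit as $t\to0$.  Write $X=aX_0+X'+\sum(e_\gamma E_\gamma+f_\gamma F_\gamma)$, where $X'\in\ag$ is orthogonal to $X_0$, and denote by $|\cdot|$ the $Q$-norm.

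The terms with $i=0$ or $j=0$ add up to
$$
\sum_\gamma\frac{c_\gamma}{2t}\Big((y_\gamma^2-1)f_\gamma^2+(y_\gamma^{-1}-y_\gamma)e_\gamma^2\Big)+O(t),
$$
which converges to $\tfrac12\sum(f_\gamma^2-e_\gamma^2)$.

For the other terms, we use that $\ad\kg$ is skew-symmetric and $\ad\pg$ is symmetric with respect to $Q$.  Hence, for any $X\in\ggo$, the sums over all $i,j$ of $Q([X_i,X_j],X)^2$ and of $Q([X,X_i],X_j)^2$ both equal $|X|^2$.  In each of them, the terms with $i=0$ or $j=0$ contribute $2|[X_0,X]|^2$.  As $g_t(\cdot,X)$ converges to $Q(\cdot,X-aX_0)$, the terms of $\ricci_t$ with $i,j\neq0$ converge to
$$
\tfrac14\big(|X|^2-a^2-2|[X_0,X]|^2\big)-\tfrac12\big(|X|^2-2|[X_0,X]|^2\big).
$$
Finally, $B(X,X)=a^2+|X'|^2+\sum(f_\gamma^2-e_\gamma^2)$ and $|[X_0,X]|^2=\sum c_\gamma(e_\gamma^2+f_\gamma^2)$.  Altogether,
$$
\lim_{t\to0}\ricci_t(X,X)=-a^2-\tfrac34|X'|^2-\tfrac14\sum_{\gamma>0}(1-2c_\gamma)(e_\gamma^2+f_\gamma^2).
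$$
This quadratic form is negative definite, and so is $\ricci_t$ for all sufficiently small $t$.
\end{proof}

\end{document}
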